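# Weak-coupling charge gap of the one-dimensional Kondo lattice model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The charge gap of the half-filled spin-1/2 Kondo chain, defined as the jump of the chemical potential, is studied by rigorous methods. For either sign of the Kondo coupling $\lambda_K$, we prove that $\Delta_c/|\lambda_K|$ tends to a constant $\gamma$ as $\lambda_K\to0$. This constant is fixed by a variational problem for classical spins and satisfies $1/\pi\le\gamma<0.449$. The gap is therefore asymptotically linear, but the accepted coefficient $1/2$ is too large. We also prove, at arbitrary coupling, that a sufficiently small response to the chemical potential forces an exact gap.

---

The half-filled one-dimensional Kondo lattice model (KLM) is the simplest model of a Kondo insulator. Its gaps have been examined by numerical diagonalization [1], semiclassical methods [2] and bosonization [3]. Fujimoto and Kawakami [3] argued that antiferromagnetic Kondo coupling opens both a charge gap and a spin gap. Their later analysis [4] gave an exponentially small charge gap and left open its conflict with the linear dependence found numerically. The accepted weak-coupling law, drawn from density-matrix renormalization, is $\Delta_c=\lambda_K/2$ [5]. This is the band gap in a rigid Néel background. Rigorously, the charge gap is known to be at least the spin gap [6], but the available methods for proving it nonzero, like recent ones for the Hubbard model, need strong coupling [7]. Here we establish the linear law and show that its coefficient is strictly below $1/2$, because *the carriers twist the Néel background*.

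The hamiltonian is that of ref. [3],
$$
H=-t\sum_{x,\sigma}(c^\dagger_{x\sigma}c_{x+1\sigma}+{\rm h.c.})+\lambda_K\sum_x\mathbf S_{c,x}\cdot\mathbf S_{f,x}+\lambda_f\sum_x\mathbf S_{f,x}\cdot\mathbf S_{f,x+1},\qquad\lambda_f\ge0, \tag{1}
$$
with $\mathbf S_c=c^\dagger\boldsymbol\sigma c/2$ and localized spins $\mathbf S_f$ of size $1/2$. The pure KLM has $\lambda_f=0$. We take an antiperiodic ring whose length $L$ is a multiple of four, and put
$$t=1,\qquad m=|\lambda_K|/4,\qquad \rho_x=\sum_\sigma c^\dagger_{x\sigma}c_{x\sigma}-1,\qquad Q=\sum_x\rho_x .$$
Let $E_0$ be the lowest eigenvalue of $H$ over all particle numbers, and let $e(\mu)=\lim_L L^{-1}\min{\rm spec}(H-\mu Q)$. This function is even and concave. The charge gap is the width of the half-filling plateau: $\Delta_c=2\mu_c$, where $\mu_c$ is the largest $\mu$ with $e(\mu)=e(0)$. The letter $C$ denotes constants that may change from line to line.

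Our main result is the following. *Let $\lambda_K\to0$ with either sign and $\lambda_f=O(\lambda_K^2)$. Then*
$$
\frac{\Delta_c}{|\lambda_K|}\to\gamma,\qquad \frac1\pi\le\gamma\le\frac{\sqrt2+\ln(1+\sqrt2)}4-\frac18=0.4488\ldots, \tag{2}
$$
*where $\gamma$ depends neither on the sign nor on $\lambda_f$.*

The proof rests on two further results. The first holds for all $\lambda_K$ and all $\lambda_f\ge0$. *If $e(0)-e(\mu)\le\epsilon\mu^2$ for some $0<\mu\le1$ and $\epsilon>0$, then*
$$
H-E_0\ge(1-C\epsilon^{1/17})\,\mu|Q| \tag{3}
$$
*for all large $L$ divisible by an integer that depends on $\epsilon$ and $\mu$. Here $C$ is an absolute constant. In particular $\mu_c\ge(1-C\epsilon^{1/17})\mu$.*

The second compares (1) with the classical chain, in which $\lambda_f=0$ and $2\mathbf S_{f,x}$ is a unit vector $\mathbf n_x$ chosen to minimize the energy. *In the limit taken in (2), for $0\le\mu\le m$,*
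$$
e(\mu)=e_{\rm cl}(\mu)-\frac{m^2}2-\frac{\lambda_f}4+o(m^2). \tag{4}
$$

We prove (3) first. Put $\theta=\epsilon^{1/17}$, which may be assumed small. Let $\ell=\lceil\theta^{-12}/\mu\rceil$ and $P=\lceil1/\theta\rceil$, and let $L=N\ell$ be a large multiple of $4P\ell$. Write $E(v)$ for the lowest eigenvalue of $H-\sum v_x\rho_x$.

The pseudospins $\eta^z_x=\rho_x/2$, $\eta^+_x=(-1)^xc^\dagger_{x\uparrow}c^\dagger_{x\downarrow}$ [8] commute with both exchange terms, and each hopping term commutes with $\boldsymbol\eta_x+\boldsymbol\eta_{x+1}$. Conjugate $H-\mu Q$ by $\exp(\pm i\sum\alpha_x\eta^y_x)$ and average over the two signs. The terms linear in the gradient of $\alpha$ cancel, so
$$
E(\mu\cos\alpha)\ge\min{\rm spec}(H-\mu Q)-C\sum_x(\alpha_{x+1}-\alpha_x)^2 .
$$
Hence any potential with $|v_x|\le(1-\theta)\mu$ and $|v_{x+1}-v_x|\le2\mu/\ell$ satisfies
$$
E(v)\ge E_0-CL\Bigl(\epsilon\mu^2+\frac1{\theta\ell^2}\Bigr)\ge E_0-C\theta^5\mu L/\ell. \tag{5}
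$$

Reflection positivity confines this error to the support of $v$. Let $A,B$ be hermitian and $C_i$ real, with $\sum C_i\otimes C_i$ symmetric. Then the lowest eigenvalue $\lambda_0(A,B)$ of $A\otimes1+1\otimes B-\sum C_i\otimes C_i$ obeys $2\lambda_0(A,B)\ge\lambda_0(A,\bar A)+\lambda_0(\bar B,B)$ [9].

Cut the ring at two opposite bonds. The Jordan–Wigner, particle-hole and gauge transformations of ref. [9] bring the hopping to this form, and the reflected rings are again antiperiodic. On the right half, the particle-hole transformation reverses $\rho$ and rotates $\mathbf S_c$ by $\pi$ about the $y$ axis. We apply the same rotation to $\mathbf S_f$ there. The Kondo term is then unchanged, and a cut Heisenberg bond becomes $-\lambda_f(S^x\otimes S^x+S^z\otimes S^z+iS^y\otimes iS^y)$, which has the required form. Thus $E(v)$ is at least the mean energy of the two potentials obtained by keeping one half of $v$ and continuing it by reflection with a change of sign.

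Divide the ring into cells of $P\ell$ sites. The chessboard estimate [10] iterates the last inequality: $E(v)$ is at least the average over cells of $E(v^{\rm cell})$, where $v^{\rm cell}$ is generated from one cell by such reflections. Suppose that $v$ satisfies the conditions of (5) and vanishes at the cell boundaries. Then each $v^{\rm cell}$ satisfies them too. So $E(v)$ lies below $E_0$ by at most $C\theta^4\mu$ for each cell on which $v$ is not identically zero.

Introduce the smeared charges
$$q_j=\sum_xw_j(x)\rho_x,\qquad w_j(x)=\max(0,1-|x/\ell-j|),\qquad j\in\mathbb Z_N .$$
For a set $B\subset\mathbb Z_N$ take $v=(1-\theta)\mu\sum_{j\in B}\pm w_j$ with arbitrary signs, and delete the terms centered on cell boundaries. Averaging over the $P$ positions of the cell grid gives
$$
H-E_0\ge\mu\sum_{j\in B}\bigl[\pm(1-\theta)(1-P^{-1})q_j-C\theta^4\bigr].
$$

To let the signs depend on the state, we use IMS localization [11]. Let $\chi_i$ be real functions of the $\rho_x$ with $\sum\chi_i^2=1$ on the support of $\psi$. Only the hopping fails to commute with them, so
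$$
\sum_i\langle\chi_i\psi,H\chi_i\psi\rangle\le\langle\psi,H\psi\rangle+C\|\psi\|^2\sum_{\rm bonds}\max\sum_i(\delta\chi_i)^2. \tag{6}
$$
Here $\delta\chi_i$ is the change under one hop across the bond, within the support of $\psi$.

For each $j\in B$ we split the state according to the sign of $q_j$, with a crossover of width $\theta^4$. Hops on $2\ell$ bonds change $q_j$, each by $1/\ell$. The cost per $j$ is therefore $C/(\ell\theta^8)\le C\theta^4\mu$, and we obtain the operator inequality
$$
H-E_0\ge\mu\sum_{j\in B}\bigl[(1-2\theta)|q_j|-C\theta^4\bigr]. \tag{7}
$$
By pseudospin symmetry it also holds with $q_j$ replaced by $q_j'=2\sum w_j(x)\eta^y_x$.

We next show that the charge phase is pinned. Define
$$\phi_j=\sum_{j\ell<x\le(j+1)\ell}w_j(x)\rho_x\pmod1,$$
so that $\phi_j-\phi_{j-1}=q_j$ modulo 1. The operator $U_j=e^{2\pi i\phi_j}$ is a local Lieb–Schultz–Mattis twist [12]. It is also a group commutator:
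$$
U_j=ZRZ^{-1}R^{-1},\qquad Z=e^{i\pi(q_{j-1}+q_j)},\qquad R=e^{i\pi(q_j'+q_{j+1}')/2}.
$$
Indeed, on the sites $j\ell<x\le(j+1)\ell$ the rotation $R$ reverses $\rho_x$, so the commutator is the square of the on-site factor of $Z$. On every other site, either $R$ acts trivially or $Z$ acts as a central element of SU(2).

It follows that $\|(U_j-1)\psi\|\le2\|(Z-1)\psi\|+2\|(R-1)\psi\|$. Using $|e^{ia}-1|^2\le2|a|$ and both versions of (7), we find
$$
\sum_{j\in B}{\rm dist}(\phi_j,\mathbb Z)^2\le C\Bigl[\frac{H-E_0}\mu+\theta^4|B|\Bigr]. \tag{8}
$$

It remains to locate the excess charge at a cost proportional to $Q$ and independent of $L$. By symmetry, take $Q\ge1$. Using (6), confine $\phi_0$ to arcs of length $\theta/2$, at a cost $C/(\ell\theta^2)$. On each arc lift $\phi_0$ to a real number, and define real $\phi_j$ for all integers $j$ by $\phi_j-\phi_{j-1}=q_j$. Then $\phi_{j+N}=\phi_j+Q$. A hop changes only one $\phi_j$ and its periodic images, by $\pm1/\ell$. Let $\phi(u)$ be the linear interpolation of the $\phi_j$.

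For each arc choose $Q$ consecutive half-odd integers $y$ with $\phi_0-\theta<y<\phi_N+\theta$. For $0\le u\le N$ let $\sigma_y(u)$ be $(\phi(u)-y)/\theta$, truncated to $[-1,1]$. Set $\sigma_y=-1$ for $u<0$ and $\sigma_y=1$ for $u>N$. Call an interval of length $2^k$ *balanced* if the mean of $\sigma_y$ on it has modulus at most
$$b_k=\tfrac14+\tfrac12\,2^{-k/4}.$$
A sufficiently long interval centered on $[0,N]$ is always balanced.

Suppose that a given interval of length $2^{k+1}$ is balanced throughout the support of the state. Consider the nine equally spaced subintervals of length $2^k$ running from its left half to its right half, with means $\bar\sigma_i$. At least one has $|\bar\sigma_i|\le b_{k+1}$. If the means of the two halves have the same sign, one of the halves does. Otherwise the sequence changes sign, in steps of at most $1/4$.

Let $\zeta$ equal 1 on $[-b_{k+1},b_{k+1}]$ and fall linearly to zero at $\pm b_k$. Apply (6) with
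$$\chi_i=\zeta(\bar\sigma_i)\Big/\Bigl[\sum_{i'}\zeta(\bar\sigma_{i'})^2\Bigr]^{1/2}.$$
Each piece now has a definite balanced interval of length $2^k$. At most $C2^k\ell$ bonds matter, and a hop changes each mean by at most $2/(2^k\theta\ell)$. The cost is thus $C2^{-k/2}/(\theta^2\ell)$, which is summable over $k$. Descending to $k=0$ for every $y$ costs at most $C\theta^{10}\mu Q$ in all.

In each final piece, every $y$ has a definite balanced interval of unit length. That interval contains a point $u$ with $|\phi(u)-y|<\theta$, since otherwise $\sigma_y$ would be identically $1$ or $-1$ on it. Let $B$ consist of the nodes within distance $\theta^{-3}+2$ of these intervals, taken modulo $N$. Then $|B|\le C\theta^{-3}Q$.

Consider the band $|\phi-y|<\frac12-\theta$. If $\phi$ leaves it within distance $\theta^{-3}+1$ on both sides of $u$, its variation inside the band is at least $1-4\theta$. If not, at least $\theta^{-3}$ nodes of $B$ lie in the band, each with ${\rm dist}(\phi_j,\mathbb Z)\ge\theta$. The bands are disjoint modulo $Q$, so nothing is counted twice, and
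$$
\sum_{j\in B}\bigl[|q_j|+\theta\,{\rm dist}(\phi_j,\mathbb Z)^2\bigr]\ge(1-4\theta)Q .
$$
By (7) and (8), every normalized piece has energy at least $E_0+(1-C\theta)\mu Q$. Subtracting the localization cost proves (3).

Our second task is to bound the doping threshold of the classical chain. Let $T$ be the one-body hopping matrix. For a vector field $b$, write $\hat b$ for multiplication by $\mathbf b_x\cdot\boldsymbol\sigma$. The electrons in this field have the grand-canonical ground-state energy
$$
\Omega(b)=-\tfrac12{\rm Tr}\,|T+m\hat b-\mu| .
$$
The sign of $\lambda_K$ is immaterial here. Since $\Omega$ is concave in $b$, its minimum over $|\mathbf b_x|\le1$ is attained on unit vectors and equals $Le_{\rm cl}(\mu)+o(L)$.

Repeat a unit field $n$ periodically, and let $\nu$ be the normalized distribution of $x=E^2$ over the Bloch spectrum of $T+m\hat n$. Time reversal combined with the sublattice sign makes this spectrum symmetric. Hence
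$$\Omega(n)/L=-\int\max(\sqrt x,\mu)\,d\nu+O(1/L).$$
The measure satisfies
$$
\int x\,d\nu=2+m^2,\qquad\int\ln|x-z|\,d\nu(x)\ge0\quad(z\ge0). \tag{9}
$$
The inequality is the positivity contained in the Thouless formula [13]. It follows from Jensen's formula at the energies $\pm\sqrt z$, because the characteristic polynomial is a trigonometric polynomial in the Bloch phase whose leading coefficient has modulus one. The Néel field gives the arcsine law $\nu_0$ on $J=[m^2,m^2+4]$, for which equality holds at every $z\in J$.

We exploit (9) through the standard one-cut construction of potential theory [13]. Put
$$
\Gamma(x)=(x-m^2)(x-m^2-4),\qquad\beta=\int\frac{d\nu_0(z)}{2\sqrt z},\qquad M(x)=\int\frac{d\nu_0(z)}{2\sqrt{xz}\,(\sqrt x+\sqrt z)},
$$
$$
W(x)=\beta x-\sqrt x-\frac1\pi\int_J\ln|x-z|\,M(z)\sqrt{-\Gamma(z)}\,dz+{\rm const}.
$$
With the branch $\sqrt\Gamma\sim x$ at infinity, the function
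$$
\sqrt{\Gamma(x)}\int\frac{\beta-1/(2\sqrt z)}{x-z}\,d\nu_0(z)=\beta-\frac1{2\sqrt x}-\sqrt{\Gamma(x)}\,M(x)
$$
is analytic off $J$ and vanishes at infinity. Its jump across $J$ identifies it as the Cauchy transform of $M\sqrt{-\Gamma}/\pi$. Thus $W'=M\,{\rm Re}\sqrt\Gamma$. We can therefore choose the constant so that $W=0$ on $J$ and $W\ge0$ for all $x\ge0$.

The function $W+\sqrt x$ increases on $[0,m^2]$ and is at least $m$ beyond, so it dominates $\max(\sqrt x,W(0))$. For $\mu\le W(0)$, eq. (9) now gives
$$
\int\max(\sqrt x,\mu)\,d\nu\le\int(W+\sqrt x)\,d\nu\le\int(W+\sqrt x)\,d\nu_0=\int\sqrt x\,d\nu_0 .
$$
So the Néel state is optimal and $e_{\rm cl}(\mu)=e_{\rm cl}(0)$ in this range.

In $W(0)=\int_0^{m^2}M|\Gamma|^{1/2}dx$, substitute $x=m^2a^2$ and $z=m^2\cosh^2s$. Fatou's lemma gives
$$
\liminf_{m\to0}\frac{W(0)}m\ge\frac1\pi\int_0^1da\,\sqrt{1-a^2}\int_{-\infty}^\infty\frac{ds}{a+\cosh s}=\frac2\pi\int_0^1\arccos a\,da=\frac2\pi. \tag{10}
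$$
The value $2m/\pi$ is the familiar kink energy of the Gross–Neveu and Peierls models [14].

For the opposite bound we use a spiral, as in mean-field studies of the doped KLM [15]. The field $\mathbf n_x=(-1)^x(\cos2\alpha x,\sin2\alpha x,0)$ produces the two bands
$$2\sin k\sin\alpha\pm(4\cos^2k\cos^2\alpha+m^2)^{1/2}.$$
Take $\alpha=m/4$. Filling the lower band costs at most $2\alpha^2/\pi$ per site above the Néel state. Filling also the upper band for $|k+\pi/2|<m/2$ gives
$$
e_{\rm cl}(\mu)-e_{\rm cl}(0)\le\frac{m^2}{2\pi}\Bigl[\int_0^1\sqrt{1+s^2}\,ds-\frac14-\frac\mu m\Bigr]+o(m^2). \tag{11}
$$
The bracket is negative when $\mu/m$ exceeds $0.8977\ldots$, which is below the rigid-band threshold $\mu=m$.

The proof of (4) requires a separation of scales for arbitrary fields with $|\mathbf b_x|\le3$. From now on $L\to\infty$ is taken before $m\to0$, and errors that vanish in the first limit are omitted. Put $\tilde{\mathbf b}_x=(-1)^x\mathbf b_x$ and
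$$
A_\kappa(b)=\frac{\tanh\kappa}L\sum_{x,y}e^{-2\kappa|x-y|}\,\mathbf b_x\cdot\mathbf b_y,\qquad I(\kappa_0,b)=\frac1{2\pi}\int_{\kappa_0}^\infty\frac{A_\kappa(\tilde b)}{\sinh\kappa}\,d\kappa .
$$
The quadratic form $A_\kappa$ has the Fourier multiplier $\sinh^2\kappa/[\sinh^2\kappa+\sin^2(k/2)]$. It is therefore nonnegative, increasing in $\kappa$, and bounded by the mean of $|\mathbf b_x|^2$.

The scaled energy gain $g(b)=[\Omega(0)-\Omega(b)]/(m^2L)$ can be written as
$$
g(b)=\frac1{\pi m^2}\int_0^\infty F_\omega(b)\,d\omega,\qquad F_\omega(b)=\frac1L\ln\left|\frac{\det(T+m\hat b-\mu-i\omega)}{\det(T-\mu-i\omega)}\right| .
$$
With $\omega=2\sinh\kappa$, the free resolvent $G=(T-i\omega)^{-1}$ has the kernel $i^{1+|x|}e^{-\kappa|x|}/(2\cosh\kappa)$. Its Hilbert–Schmidt norm obeys $\|G\|_2^2\le L/\omega$. For two fields put $d=b-b'$ and $D_\kappa=A_\kappa(d)+A_\kappa(\tilde d)$. We claim that
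$$
F_\omega(b)=\frac{m^2A_\kappa(\tilde b)}{2\sinh2\kappa}+O(m^3/\omega^2)\qquad(\omega\ge8m), \tag{12}
$$
$$
|F_\omega(b)-F_\omega(b')|\le C\,\frac{m^2}\omega\Bigl(1+\frac m\omega\Bigr)^2D_\kappa^{1/2}, \tag{13}
$$
$$
|F_\omega(b)|\le Cm\,[1+\ln(m/\omega)]\qquad(\omega\le m). \tag{14}
$$

Equation (12) is the second-order expansion of the logarithm in $V=m\hat b-\mu$, whose norm is at most $4m$.

For (13), interpolate linearly between the two fields and let $G_V$ be the full resolvent. The derivative of $F_\omega$ is $(m/L)\,{\rm Re\,Tr}\,G_V\hat d$. Insert $G_V=G-GVG+GVG_VVG$. The first trace vanishes by the spin sum. The second is at most $CL(m/\omega)D_\kappa^{1/2}$, by the Schwarz inequality for $A_\kappa$. The third is at most $16m^2\|G\hat dG\|_2\|G_V\|_2$. Here $\|G_V\|_2\le(1+4m/\omega)\|G\|_2$. Moreover $G^\dagger G={\rm Im}\,G/\omega$ is supported on even separations, so
$$\|G\hat dG\|_2^2=\frac{LD_\kappa}{2\omega^2\sinh2\kappa}\le\frac{LD_\kappa}{2\omega^3}.$$
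This proves (13).

For (14), compare with $\omega=m$. At that frequency (13) with $b'=0$ gives $|F_m|\le Cm$, and $\|G_V\|_2^2\le CL/m$. Then apply
$$0\le\ln\frac{x^2+m^2}{x^2+\omega^2}\le C\Bigl(1+\ln\frac m\omega\Bigr)\frac{m^2}{x^2+m^2}$$
to the eigenvalues in both determinants.

We now integrate over $\omega$. Let $\Lambda=\ln(1/m)$ and $\kappa_1=\Lambda^{-24}$. Then
$$
g(b)=I(m,b)+O(1), \tag{15}
$$
$$
g(b)-g(b')=I(\kappa_1,b)-I(\kappa_1,b')+O(\Lambda D_{\kappa_1}^{1/2})+o(1). \tag{16}
$$
For (16), use (14) below $\omega=m\Lambda^{-1/2}$, (13) from there up to $\kappa=\kappa_1$, and (12) above.

Let $g_*$ be the maximum of $g$ over $|\mathbf b_x|\le1$, attained at a unit field $n$. Compare $n$ with the Néel field in (15). Since $A_\kappa(\tilde n)\le1$ is increasing in $\kappa$, we find $A_\kappa(\tilde n)\to1$ for each fixed $\kappa$. In particular, the mean of $|\tilde{\mathbf n}_{x+1}-\tilde{\mathbf n}_x|$ tends to zero.

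We bring in the quantum spins by combining a Schrieffer–Wolff rotation with coherent-state bounds [16]. Write the Kondo term as $m\sum\boldsymbol\tau_x\cdot\mathbf s_x$, with $\boldsymbol\tau=2\mathbf S_f$ and $\mathbf s=2\,{\rm sgn}(\lambda_K)\mathbf S_c$, and denote the hopping term by $H_t$. Let $\mathbf a_x$ be the translates of a fixed antihermitian electron bilinear of finite range, which conserves $Q$ and is a vector under spin rotations. Put $\mathbf u_x=\mathbf s_x+\frac12[\mathbf a_x,H_t]$.

In the Fermi sea $|0\rangle$, rotation invariance gives $\langle[a_x^\alpha,u_x^\beta]\rangle=-\chi\delta_{\alpha\beta}$. With $|v\rangle=-a^z_x|0\rangle$,
$$-\chi=2\,{\rm Re}\langle v|s_x^z|0\rangle+\langle v|(H_t-\langle H_t\rangle)|v\rangle .$$
Finite-range kernels are dense among particle-hole amplitudes. So $\chi$ can be made arbitrarily close to
$$
\frac1{4\pi^2}\int_{-\pi/2}^{\pi/2}\!\int_{-\pi/2}^{\pi/2}\frac{dk\,dk'}{\cos k+\cos k'}=\frac14. \tag{17}
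$$

Conjugate $H-\mu Q$ by $\exp(m\sum\boldsymbol\tau_x\cdot\mathbf a_x)$. Up to an error of norm $O(m^3L)$, the result is
$$
H-\mu Q+m\sum_x\boldsymbol\tau_x\cdot[\mathbf a_x,H_t]+m^2\sum_{x,y}[\boldsymbol\tau_x\cdot\mathbf a_x,\boldsymbol\tau_y\cdot\mathbf u_y]. \tag{18}
$$
The same expansion holds for the electrons in a classical field, with $\boldsymbol\tau$ replaced by $\mathbf b$ and $\lambda_f=0$. Every term of (18) is at most linear in each $\boldsymbol\tau_x$, except for those with $x=y$. These equal $m^2$ times
$$
\sum_\alpha[a_x^\alpha,u_x^\alpha]+i\sum_{\alpha\beta\delta}\varepsilon_{\alpha\beta\delta}\,\tau_x^\delta\{a_x^\alpha,u_x^\beta\}. \tag{19}
$$

All states used below have kinetic energy within $O(mL)$ of the minimum. Any weak limit of their translation averages therefore restricts to the Fermi sea on the electrons. This restriction is pure, so the electrons factor out of the limit. Consequently the mean of (19) tends to $-3\chi$. The mean of its classical counterpart $[\mathbf n_x\cdot\mathbf a_x,\mathbf n_x\cdot\mathbf u_x]$ tends to $-\chi$.

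For an upper bound, test (18) with spin coherent states along the optimal $n$, and with the electrons in the ground state of the rotated classical hamiltonian. Since $n$ is locally Néel,
$$
e(\mu)\le e_{\rm cl}(\mu)-2\chi m^2-\lambda_f/4+o(m^2). \tag{20}
$$

For a lower bound, use on each site the coherent-state resolution of the identity $d\Pi=(1+\mathbf e\cdot\boldsymbol\tau)\,d^2\mathbf e/4\pi$, with $\mathbf b=3\mathbf e$. It satisfies $\int\mathbf b\,d\Pi=\boldsymbol\tau$ and $\int b^\alpha b^\beta d\Pi=3\delta_{\alpha\beta}$. Integrating the rotated classical hamiltonian against $\prod_xd\Pi_x$ thus reproduces (18) without its Heisenberg term, except that (19) is replaced by $3\sum_\alpha[a^\alpha_x,u^\alpha_x]$. The mean of the latter tends to $-9\chi$.

The ground state of (18) defines, through $\prod_xd\Pi_x$, a probability law for $b$. Denoting its expectation by $\mathbb E$, we obtain
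$$
e(\mu)\ge e_{\rm cl}(\mu)-m^2[\mathbb E\,g(b)-g_*]+6\chi m^2+\frac{\lambda_f}{4L}\sum_x\langle\boldsymbol\tau_x\cdot\boldsymbol\tau_{x+1}\rangle-o(m^2). \tag{21}
$$
We must show that $\mathbb E\,g(b)\le g_*+2+o(1)$ and that the spins are locally Néel.

Divide the ring into blocks of $2r$ sites. In each block replace $\mathbf b_x$ by its mean $\bar{\mathbf b}$ over the $r$ sites of the same parity, shortened to unit length if it is longer. Call the resulting field $b'$, so that $g(b')\le g_*$.

For a unit vector $\mathbf k$ and $0\le s\le1$, we have $\|\int e^{s\mathbf k\cdot\mathbf b}d\Pi\|\le e^{s+Cs^2}$. Multiply over the $r$ sites, take $s=r^{-1/2}$ and average over $\mathbf k$. This gives $\mathbb E\,e^{\sqrt r(|\bar{\mathbf b}|-1)}\le C\sqrt r$. By Jensen's inequality and $|\bar{\mathbf b}|\le3$, the mean square of the shortening is at most $Cr^{-1/3}$. Both $b-\bar b$ and its staggered version are lattice derivatives of fields bounded by $Cr$. Choosing $r=\lceil\kappa^{-1/2}\rceil$ for $\kappa\le1$, we find
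$$
\mathbb E\,D_\kappa\le C(\kappa^2r^2+r^{-1/3})\le C\kappa^{1/6},\qquad\bar A_\kappa\equiv\mathbb E\,A_\kappa(\tilde b)\le1+C\kappa^{1/12}. \tag{22}
$$

Equations (20) and (21) imply $\mathbb E\,g(b)\ge g_*-C$. By (15), it follows that $\int_m^\infty(\bar A_\kappa-1)\,d\kappa/\sinh\kappa\ge-C$. Monotonicity in $\kappa$ and (22) then give
$$
\bar A_\kappa\ge1-C/\Lambda\qquad(\kappa\ge\kappa_1). \tag{23}
$$

Take a weak limit of the translation-averaged spin states, and decompose it into states ergodic under translation by two sites. Since $\mathbb E\,\mathbf b_x\cdot\mathbf b_y=\langle\boldsymbol\tau_x\cdot\boldsymbol\tau_y\rangle$ for $x\ne y$, the limiting $\bar A_\kappa$ tends as $\kappa\to0$ to the average of $|\langle\boldsymbol\tau_0\rangle-\langle\boldsymbol\tau_1\rangle|^2/4$ over these components. By (23) this average takes its largest possible value, one. Almost every component therefore has pure, opposite spin states on the two sublattices, and is a Néel product state.

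Thus $\langle\boldsymbol\tau_x\cdot\boldsymbol\tau_y\rangle\to(-1)^{x-y}$ on average for $x\neq y$. Since $|\mathbf b_x|^2=9$, we get $\bar A_\kappa\to1+8\tanh\kappa$.

Now apply (16) with $r=\lceil\kappa_1^{-1/2}\rceil$. By (22), $\Lambda\,\mathbb E\,D_{\kappa_1}^{1/2}\le C/\Lambda$. By (22), (23) and monotonicity, $\mathbb E\,A_\kappa(\tilde b')\ge1-C/\Lambda$ for $\kappa\ge\kappa_1$. Therefore
$$
\mathbb E\,g(b)-g_*\le\frac1{2\pi}\int_{\kappa_1}^\infty\frac{\bar A_\kappa-1}{\sinh\kappa}\,d\kappa+\frac{C\ln\Lambda}\Lambda+o(1)\le\frac4\pi\int_0^\infty\frac{d\kappa}{\cosh\kappa}+o(1)=2+o(1),
$$
where (22) supplies an integrable upper bound. So (21) gives $e\ge e_{\rm cl}-(2-6\chi)m^2-\lambda_f/4-o(m^2)$. Letting $\chi\to1/4$ here and in (20) proves (4).

To complete the proof of (2), we show that the classical function
$$f_m(u)=\frac{e_{\rm cl}(0)-e_{\rm cl}(um)}{m^2},\qquad0\le u\le1,$$
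has a limit as $m\to0$. It equals $g(n)-g(\text{Néel})$ for the optimal field $n$ at $\mu=um$, and it is bounded by (15). For an integer $p\ge1$, stretch this field by setting $\tilde{\mathbf n}'_x=\tilde{\mathbf n}_{\lceil x/p\rceil}$. We use $n'$ as a trial field at coupling $m/p$ and chemical potential $um/p$. Split the two frequency integrals at $Km$ and $Km/p$ respectively, with $K$ large and fixed.

By (12), the high frequencies contribute $-(2\pi)^{-1}\int[1-A_\kappa]\,d\kappa/\sinh\kappa+O(1/K)$ in each case. Summing a geometric series gives
$$
1-A_{\kappa/p}(\tilde n')=\frac{\sinh2\kappa}{p\sinh(2\kappa/p)}\,[1-A_\kappa(\tilde n)] .
$$
The additional loss for $n'$ is therefore at most
$$
\frac1{2\pi}\int_0^\infty\Bigl(\frac{\sinh2\kappa}{2\kappa^2}-\frac1{\sinh\kappa}\Bigr)[1-A_\kappa(\tilde n)]\,d\kappa+O(1/K)+o(1).
$$
The integral tends to zero by dominated convergence, because $1-A_\kappa(\tilde n)$ tends to zero and is at most $Ce^{-2\kappa}$.

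At low frequencies, $F_\omega/m$ is the real part of an analytic function of $\xi=(\mu+i\omega)/m$. The derivation of (13) shows that this function is locally bounded, uniformly in $m$, for $|{\rm Re}\,\xi|<2$ and ${\rm Im}\,\xi>0$. For imaginary $\xi$ with $|\xi|\ge8$, its expansion in the field converges uniformly. Up to a numerical factor and a factor $1+o(1)$, the term of order $k\ge2$ is
$$
\frac{m^{k-1}}L\sum_{x_1,\dots,x_k}(-1)^{\sum'x_i}\,e^{-\kappa\sum_i|x_{i+1}-x_i|}\;{\rm tr}\prod_i(\tilde{\mathbf n}_{x_i}\cdot\boldsymbol\sigma)+O(m).
$$
The sum runs over closed paths without coincident successive points, and $\sum'$ runs over the points at which the path does not turn back.

Suppose that such a point is present. Summing over it between its two neighbors, we bound the contribution by a constant times $m$ plus the mean of $|\tilde{\mathbf n}_{x+1}-\tilde{\mathbf n}_x|$. This tends to zero for both $n$ and $n'$. The remaining terms differ by $o(1)$ from integrals over the rescaled step function $s\mapsto\tilde{\mathbf n}_{\lceil s/m\rceil}$, which is the same function for $n$ and $n'$.

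By Vitali's theorem, the two analytic functions differ by $o(1)$ throughout the half-strip, uniformly in $p$. The same holds for the two Néel fields. Equations (13) and (14) allow us to integrate over the low frequencies. Letting $K\to\infty$, we obtain
$$f_{m/p}(u)\ge f_m(u)-o(1),$$
uniformly in $p$. Since $f_m$ is continuous in $m>0$, it follows that $\liminf f_m\ge\limsup f_m$. Hence the limit $f(u)$ exists, and it is nondecreasing.

By (4), the quantum chain has the same limit: $[e(0)-e(um)]/m^2\to f(u)$. If $f(u)>0$, then $\mu_c<um$ for small $m$. If $f(u)=0$, then (3) applies with arbitrarily small $\epsilon$ and gives $\liminf\mu_c/m\ge u$. Therefore $\Delta_c/|\lambda_K|$ converges to
$$
\gamma=\tfrac12\sup\{u:\ f(u)=0\}. \tag{24}
$$
The bounds in (2) follow from (10) and (11). This completes the proof.

Two by-products deserve mention. Expanding the Néel energy in (4) and restoring $t$ gives the half-filled ground-state energy per site,
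$$
e(0)=-\frac{4t}\pi-\frac{\lambda_K^2}{32\pi t}\Bigl[\ln\frac{32t}{|\lambda_K|}+\frac12+\pi\Bigr]-\frac{\lambda_f}4+o(\lambda_K^2/t).
$$
The term $\pi$ in the bracket is the entire quantum correction at this order. Also, (3) restricts any possible gapless point of (1), at any coupling. There one must have $e(0)-e(\mu)\ge c\mu^2/t$ for all $0<\mu\le t$, with an absolute constant $c>0$.

Several questions are left open. We have not evaluated $\gamma$ in closed form. Its lower bound applies, through (3), to the addition of even a single electron. Its upper bound concerns the jump of the chemical potential, and the one- and two-electron thresholds could lie higher if the carriers bind into larger groups. For fixed $\lambda_f>0$, and at intermediate $\lambda_K$, the criterion (3) remains valid, but we have not verified its hypothesis. Our arguments neither use nor establish the spin gap.

---

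**References**

[1] H. Tsunetsugu, Y. Hatsugai, K. Ueda and M. Sigrist, Phys. Rev. B **46**, 3175 (1992).

[2] A. M. Tsvelik, Phys. Rev. Lett. **72**, 1048 (1994). The carriers are described there as spin polarons.

[3] S. Fujimoto and N. Kawakami, J. Phys. Soc. Jpn. **63**, 4322 (1994).

[4] S. Fujimoto and N. Kawakami, arXiv:cond-mat/9702222.

[5] N. Shibata, T. Nishino, K. Ueda and C. Ishii, Phys. Rev. B **53**, R8828 (1996); H. Tsunetsugu, M. Sigrist and K. Ueda, Rev. Mod. Phys. **69**, 809 (1997).

[6] G.-S. Tian, Phys. Rev. B **58**, 7612 (1998).

[7] D. A. Yarotsky, Commun. Math. Phys. **261**, 799 (2006); T. Grover, arXiv:2612.19847.

[8] C. N. Yang and S. C. Zhang, Mod. Phys. Lett. B **4**, 759 (1990).

[9] E. H. Lieb, Phys. Rev. Lett. **73**, 2158 (1994); N. Macris and B. Nachtergaele, J. Stat. Phys. **85**, 745 (1996), Lemmas 2.1 and 2.2.

[10] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978), Theorem 4.1, applied to $e^{-E(v)}$.

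[11] H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon, *Schrödinger Operators* (Springer, 1987), Sec. 3.1.

[12] E. H. Lieb, T. Schultz and D. Mattis, Ann. Phys. **16**, 407 (1961). For the KLM see M. Yamanaka, M. Oshikawa and I. Affleck, Phys. Rev. Lett. **79**, 1110 (1997).

[13] D. J. Thouless, J. Phys. C **5**, 77 (1972); E. B. Saff and V. Totik, *Logarithmic Potentials with External Fields* (Springer, 1997). Optimality of the staggered classical configuration at $\mu=0$ goes back to T. Kennedy and E. H. Lieb, Physica A **138**, 320 (1986).

[14] R. F. Dashen, B. Hasslacher and A. Neveu, Phys. Rev. D **12**, 2443 (1975); H. Takayama, Y. R. Lin-Liu and K. Maki, Phys. Rev. B **21**, 2388 (1980).

[15] M. Hamada and H. Shimahara, Phys. Rev. B **51**, 3027 (1995).

[16] J. R. Schrieffer and P. A. Wolff, Phys. Rev. **149**, 491 (1966); E. H. Lieb, Commun. Math. Phys. **31**, 327 (1973).
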